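\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Diff}{\operatorname{Diff}_{\mathrm{vol}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\va}{\varepsilon}

\title{No Stable Ergodicity in the $\mathcal C^1$ Category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, on every closed manifold of dimension at least two, non-ergodic maps are dense among the volume preserving $\mathcal C^1$ diffeomorphisms. Thus no diffeomorphism is stably ergodic in the $\mathcal C^1$ category. This includes all linear automorphisms of tori, for which it answers in the negative the $\mathcal C^1$ case of a question of Hirsch, Pugh and Shub. The core of the proof is a small perturbation that sends most of a given union of unstable plaques onto a given union of stable plaques.
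\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d\geq2$, with a smooth volume $m$ of total mass one. We write $\Diff^k(M)$ for the space of $\mathcal C^k$ diffeomorphisms that preserve $m$. A map is \emph{stably ergodic} in $\Diff^k(M)$ if it has a neighbourhood in that space made of ergodic maps.

For $k>1$ there are many such maps. The first ones were the Anosov diffeomorphisms \cite{An}. They were followed by large classes of partially hyperbolic systems \cite{GPS,BW,ACW2}, and by examples with only a dominated splitting \cite{Ta}. Hirsch, Pugh and Shub \cite{HPS} asked whether every ergodic automorphism of $\T^N$ is stably ergodic. For two dimensional center and $k=22$ this was proved by Rodriguez Hertz \cite{RH} under an algebraic assumption, which Argentieri and Ulliana removed \cite{AU}, \cite[Chapter 2]{U}.

All of these results go through the Hopf argument, which needs distortion estimates. Even when the perturbation is only required to be small in the $\mathcal C^1$ topology, the perturbed map is required to be more regular. As pointed out in \cite{AU,U}, this leaves the following basic problem.

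\begin{question}
Is there any diffeomorphism which is stably ergodic in $\Diff^1(M)$?
\end{question}

Distortion estimates for hyperbolic maps survive under a Dini condition on the derivative \cite{Bk}, and they fail in class $\mathcal C^1$. Bowen \cite{Bo} built a $\mathcal C^1$ horseshoe of positive area, and Robinson and Young \cite{RY} placed one inside an Anosov diffeomorphism, but these constructions do not preserve volume. Quas \cite{Q}, building on Bramson and Kalikow \cite{BK}, found $\mathcal C^1$ expanding maps of the circle that preserve Lebesgue measure and are not ergodic. For conservative diffeomorphisms, the known obstruction is topological: a stably ergodic map is robustly transitive, so it has a dominated splitting \cite{BDP,AM,Av}. This obstruction is far from deciding the question. Indeed, Avila, Crovisier and Wilkinson \cite{ACW} proved that the $\mathcal C^1$-generic map with a dominated splitting is ergodic.

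Our result is that the answer is negative on every manifold.

\begin{theorem}\label{main}
The diffeomorphisms that have a compact invariant set $\Lambda$ with $0<m(\Lambda)<1$ are dense in $\Diff^1(M)$. In particular, no diffeomorphism is stably ergodic in $\Diff^1(M)$.
\end{theorem}

The following consequence shows that the regularity in the theorems of \cite{An,RH,AU} cannot be lowered to $\mathcal C^1$ for any of the maps to which they apply.

\begin{corollary}
Every linear automorphism of $\T^N$, $N\geq 2$, is a $\mathcal C^1$ limit of non-ergodic volume preserving diffeomorphisms. Every volume preserving Anosov diffeomorphism, in any dimension, is a $\mathcal C^1$ limit of non-ergodic ones.
\end{corollary}

We stress that no assumption is made on the dimensions of the invariant bundles, on conformality, or on uniform hyperbolicity. On the other hand, the maps we produce are only $\mathcal C^1$, so Theorem \ref{main} has no bearing on the conjectures of Pugh and Shub for smoother maps.

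\section{Background and Organization}

\subsection{Dominated Splittings}\label{dominated}

A map in $\Diff^1(M)$ is \emph{nonuniformly Anosov} if it has a dominated splitting $TM=E^+\oplus E^-$ such that, almost everywhere, the Lyapunov exponents are positive along $E^+$ and negative along $E^-$. We use three known facts about $\Diff^1(M)$.
\begin{itemize}
\item Smooth maps are dense \cite{Av}.
\item A map with a neighbourhood of transitive maps has a dominated splitting \cite{BDP,AM,Av}.
\item For a generic map, either all Lyapunov exponents vanish almost everywhere, or the map is ergodic and nonuniformly Anosov \cite{ACW}.
\end{itemize}
Suppose that a non-empty open set contains no map as in Theorem \ref{main}. Its elements are then transitive, so they have dominated splittings, and their exponents do not all vanish. Hence one of them is ergodic and nonuniformly Anosov. It is therefore enough to approximate such a map $f_0$, which we fix from now on.

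Choose a Riemannian metric with $\|Df_0|_{E^-}\|\,\|(Df_0|_{E^+})^{-1}\|<\lambda<1$ everywhere \cite{Go}. Fix also finitely many volume preserving charts \cite{Mo}, and a triangulation in which every simplex lies inside a chart. For large $N$, the functions $\frac1N\log\|Df_0^N|_{E^-}\|$ and $\frac1N\log\|(Df_0^N|_{E^+})^{-1}\|$ have negative integrals. Let $h^-$ and $h^+$ be smooth functions which are strictly larger than these, with integrals less than $-3\beta_0<0$.

The unstable and stable cones are $\{|v^-|\leq|v^+|\}$ and $\{|v^+|\leq|v^-|\}$. By the usual cone criterion there is $\va_0>0$ with the following property. Let $(z_t)$ be an $\va_0$-pseudo-orbit of $f_0$, and let $D_t$ be linear maps which are $\va_0$-close to $Df_0(z_t)$. Then the maps $D_t$ strictly preserve the unstable cones and their inverses strictly preserve the stable ones. Moreover, if $v_{t+1}=D_tv_t$ and $i<j$, then
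\begin{equation}\label{cones}
\begin{aligned}
|v_j|&\leq C\exp\Big(\sum_{i\leq t<j}h^-(z_t)\Big)|v_i|&&\text{if $v_j$ is in the stable cone,}\\
|v_i|&\leq C\exp\Big(\sum_{i\leq t<j}h^+(z_t)\Big)|v_j|&&\text{if $v_i$ is in the unstable cone.}
\end{aligned}
\end{equation}
All maps below are $\va_0/2$-close to $f_0$ in $\Diff^1(M)$. By the mean value theorem, the invariance of the cones and \eqref{cones} also apply to the difference, read in charts, of two orbits that stay close to each other.

\subsection{Towers}

Everything will depend on one large parameter $L$. The letters $C,c$ denote positive constants that depend only on the choices above. We put
\[
\delta=\exp(-L^{0.1}),
\]
and we call a quantity \emph{negligible} if it is $O(\delta^c)$. The next definition involves a small constant $b\in(0,0.01)$ and large constants $C_2\ll C_1$, which are fixed along the proof.

Let $f\in\Diff^1(M)$, and let $B\subset M$ and $\tau:B\to\N$ be measurable. The \emph{segment} of $z\in B$ is $z,fz,\dots,f^{\tau(z)}z$. We denote by $\Sigma$ the set of all first and last points of segments.

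\begin{definition}
The triple $(f,B,\tau)$ is an \emph{$(L,\gamma,\beta)$-tower} if $m(B)\geq L^{-2}$ and the following conditions hold, the first three for every $z\in B$.
\begin{enumerate}
\item[(T1)] We have $C_1L\leq\tau(z)\leq L^{1+b}$. The $e^{-L}$-neighbourhood of $\Sigma$ has volume at most $m(B)\log L$, and it does not contain $f^tz$ for $0<t<\tau(z)$.
\item[(T2)] For $-C_1L\leq t\leq\tau(z)+C_1L$, the map $f$ is $\mathcal C^4$ on the $e^{-L}$-neighbourhood of $f^tz$, with norm at most $e^L$.
\item[(T3)] For $0\leq i<j\leq\tau(z)$ we have $\sum_{i\leq t<j}h^\pm(f^tz)\leq L-\beta(j-i)$. For $(i,j)=(0,\tau(z))$ this holds without the term $L$.
\item[(T4)] If $z$ is uniformly distributed in $B$, then $(z,f^{\tau(z)}z)$ can be coupled with a pair of independent identically distributed points, so that both distances are at most $e^{-C_2L}$ with probability at least $1-\gamma$.
\end{enumerate}
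The \emph{mass} of the tower is $\int_B\tau\,dm$ and its \emph{spread} is $m(B)\max\tau$.
\end{definition}

By (T1), the points $f^tz$ with $z\in B$ and $0\leq t<\tau(z)$ are all distinct. They form an almost invariant set, whose volume is the mass. The main step of the proof makes a tower much taller while keeping almost all of its mass.

\begin{theorem}\label{step}
Let $(f,B,\tau)$ be an $(L,\gamma,\beta)$-tower, with $L$ large, $\gamma$ small, $\beta\geq\beta_0$ and $f$ at distance at most $\va_0/4$ from $f_0$. Then there is an $(L',\gamma',\beta')$-tower $(g,B',\tau')$, with
\[
L'=L^{1+b}\log L,\qquad\gamma'=L^{-b^2/3},\qquad\beta'=\beta-L^{-b},\qquad d_{\mathcal C^1}(f,g)\leq \frac C{\log L},
\]
whose segments lie in the $e^{-L}$-neighbourhood of the union of the old ones. The spread grows at most by a factor $2\log L$. The mass decreases at most by $C(\sqrt\gamma+\gamma')$ times the old spread.
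\end{theorem}

\subsection{Plan of Proof and Structure of the Paper}

In Section \ref{prelim} we replace a tower by an affine horseshoe. Orbits of the horseshoe enter each of its boxes through thin horizontal \emph{rows}, and leave through thin vertical \emph{columns}. Using (T4), we arrange that rows and columns are evenly spread and fill the same proportion $\theta$ of the box. Volume escapes because the union of the rows is not the union of the columns.

We cannot turn rows into columns by a small rotation. Instead, we move both onto a third set of proportion $\theta$. This set is $\{\Theta\approx1\}$, where $\Theta$ is a martingale with small increments, made of waves at widely separated frequencies. Their common direction is transverse to both bundles, so the set looks the same in the two directions of time. As a row approaches the box it gets thinner, while the pulled back waves get longer. When the two scales match, a small perturbation can push the material of the row towards the crests of a wave. Section \ref{concentration} shows that these pushes concentrate the rows on $\{\Theta\approx1\}$. Time reversal does the same for the columns.

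In Section \ref{proofstep} we compute the statistics of the perturbed horseshoe and prove Theorem \ref{step}. In Section \ref{scheme} we obtain a first tower from Pesin theory, and we iterate.

Some of the ideas have precedents. Stopping the leak of a horseshoe by perturbations at finer and finer scales is the idea of \cite{Bo}, and storing one bit in many weakly biased digits is the mechanism of \cite{BK,Q}. Conservative horseshoes are made affine in \cite{ACW2}. Our vector fields are a variant of Moser's \cite{Mo}, and Lemma \ref{finemixing} is a form of the weak Bernoulli property, compare \cite{Le}.

\section{Geometric Preliminaries}\label{prelim}

In this section $(f,B,\tau)$ is as in Theorem \ref{step}.

\subsection{Flattening}

Let $\rho=e^{-C_3L}$, where $C_3$ is large, and put $C_2=C_3+20$. A \emph{patch} is a cube of the grid of side $\rho$, in the chart of a simplex, which is contained in that simplex. We only use patches that meet a segment. In each patch $Q$ we choose a point $z_Q$ of a segment. We take linear coordinates $(x^+,x^-)$ on $Q$, given by orthonormal bases of the spaces $E^\pm_f(z_Q)$.

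Two points of segments at distance at most $C\rho$ have splittings which are $e^{-200L}$-close. Indeed, fix $C'$ with $\lambda^{C'}<e^{-300}$. If $C_3$ is large, the two orbits stay $e^{-400L}$-close for $C'L$ iterates in both directions. The claim then follows from (T2) and the contraction of the graph transform.

A \emph{piece} is a set $\Pi=Q\cap f^{-1}Q'$ that contains a point $z_\Pi$ of a segment, other than the last one. By the claim, there is a volume preserving affine map $f_\Pi$, block diagonal in the coordinates of $Q$ and $Q'$, which agrees with $f$ at $z_\Pi$ and is $e^{-150L}$-close to it in $\mathcal C^1$ on $\Pi$.

\begin{lemma}
There is $\hat f\in\Diff^1(M)$, at distance at most $e^{-L}$ from $f$, which equals $f_\Pi$ at the points of each piece $\Pi$ that are at distance at least $e^{-2L}\rho$ from $\partial\Pi$.
\end{lemma}

\begin{proof}
Rescale the ball of radius $C\rho$ around $z_\Pi$ to unit size. There $k=f^{-1}f_\Pi$ fixes the origin and is $e^{-100L}$-close to the identity in $\mathcal C^4$. Join the identity to $Dk(0)$ by a short path in $SL(d,\R)$, and then to $k$ by the maps $k(sz)/s$. This isotopy is generated by divergence free fields. By the Poincar\'e lemma they are divergences of bivector fields of $\mathcal C^2$ norm $O(e^{-100L})$. Multiply these by a function supported in $\Pi$, with $\mathcal C^2$ norm $O(e^{4L})$, that equals one at rescaled distance $ce^{-2L}$ from $\partial\Pi$ and beyond. Compose $f$ with the resulting time-one maps.
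\end{proof}

\subsection{Boxes and Edges}

In the coordinates of each patch, consider the dyadic cubes with side between $e^{-12L}\rho$ and $e^{-10L}\rho$. Let $B_0$ be the set of points of $B$ with two properties. The segment stays inside patches, at distance at least $e^{-L}\rho$ from their boundaries. Its two ends are at relative distance at least $2\delta$ from the boundaries of all these dyadic cubes. The measure of $B\setminus B_0$ is negligible.

We will choose one dyadic level and call its cubes \emph{boxes}. Each box is identified, by rescaling, with a product $I^+\times I^-$ of centered unit cubes. We divide $I^\pm$ into \emph{cells} of side $2^{-G}$, where $G=\lceil L^{0.8}\rceil$. A \emph{class} $(s,i,s',j)$ consists of two boxes $s,s'$ and two cells $i\subset I^+$, $j\subset I^-$. A point of $B_0$ belongs to this class if its segment starts in $s$ with $x^+\in i$, and ends in $s'$ with $x^-\in j$.

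\begin{lemma}\label{balance}
There are a choice of level, a probability vector $\pi$ on the boxes, and a matrix $P(s,s')\geq0$ with total sum $|P|$, such that:
\begin{enumerate}
\item $(1-C\sqrt{\gamma+L^{-1}})\,m(B)\leq|P|\leq m(B)$;
\item both marginals of $P$ equal $|P|\pi$, and $P(s,s')\leq1.1\,|P|\,\pi(s)\pi(s')$;
\item the numbers $\theta_s=|P|\pi(s)/m(s)$ are at most one;
\item the measure of the points of $B_0$ in a class is at least $P(s,s')|i||j|$, up to errors whose sum over all classes is at most $L^{-0.09}m(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu$ be the law of the finest cube that contains a uniform point of $B$, and put $\gamma_1^2=4\gamma+L^{-1}$. By (T4) there is $B_1\subset B_0$, of measure at least $(1-\gamma_1^2)m(B)$, such that
\[
W(s,s'):=m\{z\in B_1\cap s: f^{\tau(z)}z\in s'\}/m(B)\leq\nu(s)\nu(s')
\]
for the cubes of the finest level, and hence of every level. The relative entropy of the normalized $W$ with respect to $m\otimes m$ increases with the level, and lies in $[0,C\log L]$ because $m(B)\geq L^{-2}$. So there is a level at which it increases by at most $CL^{-0.2}\log L$ over the next $G$ levels. We choose that level. By Pinsker's inequality, item 4 holds for any $P\leq m(B)W$, and so does item 3.

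Keep the set $\mathcal S$ of boxes $s$ whose row sum and column sum in $W$ are both at least $(1-\gamma_1)\nu(s)$. Then $\nu(\mathcal S)\geq1-2\gamma_1$. Let $A,A'\subset\mathcal S$ have $\nu$-measures $a$ and $a'$. We claim that
\[
W(A\times A')\geq(1-10\gamma_1)(a+a'-\nu(\mathcal S)).
\]
By symmetry we may assume $a\leq a'$, and also $a'>\nu(\mathcal S)/2$. The left side is at least $a(a'-\gamma_1)$, while the right side is at most $(1-10\gamma_1)aa'/\nu(\mathcal S)\leq(1-8\gamma_1)aa'$. This proves the claim. By the max-flow min-cut theorem, some non-negative matrix bounded by $W$ has both marginals equal to $(1-10\gamma_1)\nu|_{\mathcal S}$. Multiply it by $m(B)$ to get $P$.
\end{proof}

An \emph{edge} $e$ consists of the first box $s$, the sequence of patches, and the last box $s'$ of the segment of some $z\in B_0$. We write $\tau_e$ for its length. The segment is a pseudo-orbit of the affine maps, with errors $O(e^{-150L}\rho)$. By (T3) and \eqref{cones}, any $n$ consecutive affine maps contract $x^-$ forwards, and $x^+$ backwards, by a factor $Ce^{L-\beta n}$. Therefore all the affine orbits with $x^-\in I^-$ at time $0$ and $x^+\in I^+$ at time $\tau_e$ stay $e^{-8L}\rho$-close to the segment. In particular they are orbits of $\hat f$. They take a \emph{column} $X_e\times I^-\subset s$ onto a \emph{row} $I^+\times Y_e\subset s'$. The parallelepipeds $X_e$ and $Y_e$ lie in the cells of the class of $z$, and inside $(1-\delta)I^\pm$.

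We denote the volume of the column by $w_e$. By (T1), these orbits meet no box containing a point of $\Sigma$ at intermediate times. So distinct edges have disjoint columns and disjoint rows.

The points of $B_0$ that define a given edge $e$ have measure at most $(1+e^{-L})w_e$. To see this, notice that on these points the map
\begin{equation}\label{cross}
z\mapsto\big(x^-(z),\,x^+(f^{\tau_e}z)\big)
\end{equation}
is injective, since a difference that starts in the unstable cone cannot end in the stable one. Its Jacobian is $\det\partial_{x^+}(x^+\circ f^{\tau_e})$, which is within a factor $1+e^{-L}$ of the affine one.

At time $t$ along $e$, let $A^+_{e,t}$ be the linear map from the patch coordinate $x^+$ to the coordinate in $I^+$ of the last box. Let $A^-_{e,t}$ be the one from $x^-$ to the coordinate in $I^-$ of the first box. Choosing unit vectors $v^\pm$ at random, we can ensure that
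\begin{equation}\label{generic}
|(A^\pm_{e,t})^*v^\pm|\geq\delta\|A^\pm_{e,t}\|\qquad\text{for all }t,
\end{equation}
except for edges that account for a negligible part of $B_0$. We discard those.

In each class, we now select edges in order of decreasing length, as long as their total volume does not exceed $P(s,s')|i||j|$. Let $R=L^{b+b^2/2}$. Dropping at most one of the selected edges, we split them into \emph{marked} and \emph{unmarked} ones, whose volumes do not exceed the fractions $1/R$ and $1-1/R$ of this bound. Since $w_e\leq Ce^{L-\beta C_1L}$ and there are at most $e^{2dC_2L}$ classes, the rounding errors are negligible. From now on \emph{edge} means selected edge. We have
\begin{equation}\label{selected}
\sum_e w_e\geq(1-CL^{-0.09})|P|,\qquad \sum_e w_e\tau_e\geq\int_B\tau\,dm-C(\sqrt\gamma+L^{-0.09})\,m(B)\max\tau .
\end{equation}

\subsection{Neighbourhoods of the Edges}\label{nbhds}

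Put $\ell^\pm_{e,t}=\|A^\pm_{e,t}\|^{-1}$. These are the smallest widths, in the two directions, of the image of the column at time $t$. The ratio $\ell^+/\ell^-$ is multiplied at each step by a factor in $[\lambda^{-1},C]$. It is less than $e^{-L}$ at time $0$ and more than $e^L$ at time $\tau_e$.

The \emph{middle time} of $e$ is the first one with $\ell^+>\ell^-$. We denote by $D_e$ the image of the column at that time. The times before it are \emph{early} and the others are \emph{late}. The \emph{starting time} is the last one with $\ell^+\leq\ell^-/\delta$. It comes at least $cL^{0.1}$ steps after the middle time, and at least $cL$ steps before the end.

At a late time $t$ we use the coordinates of the last box, pulled back by the affine maps. We write
\[
x=\langle v^+,x^+\rangle,\qquad y=x^-.
\]
We define $|y|_{e,t}$ as the length of $y$ in the patch at time $t$, multiplied by $|(A^+_{e,t})^*v^+|$. In other words, we rescale the patch so that the function $x$ has unit gradient. By domination,
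\begin{equation}\label{norms}
C^{-1}|\cdot|_{e,t}\leq|\cdot|_{e,t+1}\leq\lambda|\cdot|_{e,t},
\end{equation}
and at the final time this is the standard norm.

Fix smooth bump functions $\psi^\pm$ on $I^\pm$, equal to one on $(1-2\delta)I^\pm$ and supported in $(1-\delta)I^\pm$, with $k$-th derivatives $O(\delta^{-k})$. Let $\chi_e(y)$ be the copy of $\psi^-$ on $Y_e$. Define
\begin{equation}\label{U}
U_{e,t}=\{y:\ |y-y'|_{e,t}<\delta^5\text{ for some }y'\in\supp\chi_e\},
\end{equation}
and let $N_{e,t}\subset M$ be the set $(1-\delta)I^+\times U_{e,t}$ at time $t$. By \eqref{generic}, it exceeds the image of the column by at most $\delta^4\ell^+_{e,t}$, in the direction $x^-$. At early times we define $N_{e,t}$ symmetrically, exchanging the signs $\pm$ and using the first box.

\begin{lemma}\label{disjoint}
Suppose that $N_{e,t}$ meets $N_{e',t'}$, where $0\leq t<\tau_e$, $0\leq t'<\tau_{e'}$ and $(e,t)\neq(e',t')$. If $t$ is late, then so is $t'$. In that case both come strictly after the starting times, and the two edges have the same remaining patches and the same last box. The symmetric statement holds for early times.
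\end{lemma}

\begin{proof}
Let $z$ be a common point. The $\hat f$-orbit of a point of a late set follows the rest of its edge within distance $e^{-5L}\rho$. The backward orbit of a point of an early set does the same.

Suppose that $t$ is late and $t'$ is early, and assume first $\ell^+_{e,t}\leq\ell^-_{e',t'}$. Move $z$ by at most $\delta^4\ell^-_{e',t'}$ in the direction $x^-$, into the image of the column of $e$. The backward orbit of the new point still follows $e'$ into its first box, and it also follows $e$. By (T1) we get $t=t'$, and the two edges agree up to that time. Hence $\ell^-_{e,t}=\ell^-_{e',t'}\geq\ell^+_{e,t}$, so $t$ is not late. If instead $\ell^+_{e,t}>\ell^-_{e',t'}$, the symmetric argument shows that $t'$ is not early.

So both times are late. The forward orbit of $z$ follows both edges, and by (T1) their remaining parts coincide. Thus $e\neq e'$, and the supports of $\chi_e$ and $\chi_{e'}$ are within $2\delta^4\ell^+_{e,t}$ of each other at that time. Up to the starting time of $e$ this is at most $2\delta^3\ell^-_{e,t}$, which would force $Y_e$ and $Y_{e'}$ to meet. The same holds for $e'$.
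\end{proof}

\section{The Concentration Lemma}\label{concentration}

\subsection{Statement}

We now isolate what happens to the rows of one box, in the variables $(x,y)$. We let $x$ vary in $\T=\R/\mathbb Z$, and we count time so that the box is reached at $t=0$. For a small absolute constant $c_0$, put
\[
\va=\frac1{\log L},\qquad K=\lceil c_0\log^3L\rceil,\qquad\eta=L^{-c_0/100},\qquad b=\frac{c_0}{1000}.
\]
A negligible quantity stays negligible after multiplication by $L^C2^{CK}$.

A \emph{pattern of density $\theta$} is a finite family of smooth functions $\chi_e(y)\in[0,1]$, with times $t_e\in[-L^{1.01},-L^{0.9}]$ and Euclidean norms $|\cdot|_{e,t}$ for $t_e\leq t\leq0$. We define $U_{e,t}$ by \eqref{U}, and we require the following.
\begin{enumerate}
\item[(P1)] The norms satisfy \eqref{norms} and are standard at $t=0$. The function $\chi_e$ is $\delta^{-4}$-Lipschitz for $|\cdot|_{e,t_e}$.
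\item[(P2)] If $e\neq e'$ and $U_{e,t}$ meets $U_{e',t}$, then $t>\max(t_e,t_{e'})$, and the norms of $e$ and $e'$ agree from time $t$ on.
\item[(P3)] The function $\chi=\sum_e\chi_e$ is supported in $(1-\delta)I^-$, and $\{0<\chi<1\}$ has negligible measure. The average of $\chi$ on every cell is at most $\theta$, and $\int\chi\geq\theta-L^{-0.04}$.
\end{enumerate}
By (P2), the set $U_t=\T\times\bigcup_{t_e\leq t}U_{e,t}$ carries a locally constant Euclidean metric. Distances and derivatives at time $t$ refer to it. Each pattern also comes with a phase $\phi(x,y)=x+\langle v,y\rangle\in\T$, where $v$ is a unit vector.

\begin{lemma}\label{conc}
Given two patterns of the same density $\theta\in[\eta,1]$, there is a function $\Theta:\T\to[0,1]$ with a negligible period, with Lipschitz constant at most $\exp(L^{0.72})$, and with mean $\theta$ up to a negligible error, such that the following holds for each of them. There are volume preserving diffeomorphisms $g_t=k_{1,t}\circ\dots\circ k_{K,t}$, for $t<0$. Each $k_{j,t}$ is the time-one map of the divergence of a smooth time dependent bivector field, compactly supported in $U_t$. Writing $\mathcal G=g_{-1}\circ g_{-2}\circ\cdots$, we have:
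\begin{enumerate}
\item $\|Dg_t-\mathrm{id}\|\leq C\va$ and $\|g_t\|_{\mathcal C^4}\leq e^L$. This remains true if all the bivector fields are multiplied by a function with values in $[0,1]$ and $k$-th derivatives $O(\delta^{-2k})$. That function may depend on additional variables, which the flows leave fixed.
\item The map $g_t$ moves points by at most $\delta^{10}$, and it is the identity for $t\geq-L^{0.75}$. An orbit that starts with $y\in\supp\chi_e$ keeps $y\in U_{e,t}$. The map $\mathcal G$ changes $y$ by at most $\exp(-L^{0.74})$ in the standard norm.
\item On $\{\chi=1\}$, outside a set of measure at most $\eta^2$,
\[
\Theta(\phi\circ\mathcal G)\geq1-\eta\qquad\text{and}\qquad\partial_x(\phi\circ\mathcal G)\geq(1-\eta)\theta.
\]
\end{enumerate}
\end{lemma}

The rest of this section proves the lemma. Put $S(p)=\sin(2\pi p)/2\pi$ and $\xi=S'$. We will choose wavelengths $r_j\in2^{-\N}$, and we fix stopping times $t_j$, with
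\[
2jL^{0.7}\leq-\log r_j\leq(2j+1)L^{0.7},\qquad t_j=-(2K-j)\lceil L^{0.75}\rceil\qquad(1\leq j\leq K).
\]
We set $r_0=1$. The function $\Theta$ is $\theta_K$, where $\theta_0=\theta$ and
\begin{equation}\label{mart}
\theta_j(\phi)=\theta_{j-1}(\phi)+\va\,\theta_{j-1}(\phi)\big(1-\theta_{j-1}(\phi)\big)\,\xi(\phi/r_j).
\end{equation}
It has the stated period, mean and Lipschitz constant. The function $\sqrt{\theta_j(1-\theta_j)}$ is multiplied at step $j$ by $1+\frac12\va(1-2\theta_{j-1})\xi-\frac18\va^2\xi^2+O(\va^3)$. Averaging over periods, we get
\begin{equation}\label{converge}
\int\Theta(1-\Theta)\leq2(1-\va^2/20)^K\leq2\eta^5.
\end{equation}

\subsection{Adding One Wave}

We build the maps $k_{j,t}$ by induction on $j$, for all $t$ at once. They will be trivial for $t\geq t_j$ and will move points by at most $C2^Kr_j$. Item 2 follows from this and \eqref{norms}. It also follows that everything below takes place far inside $U_t$.

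Suppose that $j-1$ steps are done, and write $g_t=k_{1,t}\circ\dots\circ k_{j-1,t}$ for the current maps. Let $\phi_t=\phi\circ g_{-1}\circ\dots\circ g_t$. Let $u_t$ be the function $\chi$ transported by the maps before time $t$, and let $(1,\sigma_t)$ span the image of the $x$ direction under those maps. Our inductive assumptions are that, on $U_t$,
\begin{equation}\label{induct}
\|Dg_t-\mathrm{id}\|\leq C\va,\qquad\|D^2g_t\|\leq\frac1{\delta r_{j-1}},\qquad 2^{-j}\leq\partial_x\phi_t\leq2^{j}.
\end{equation}

\paragraph{Local coordinates.}
By \eqref{norms} and \eqref{induct}, narrow cones around the two axes are invariant. So $|\sigma_t|\leq C\va$, and $|\partial_y\phi_t|\leq C\va\,\partial_x\phi_t$ for $t\leq t_K$. Compositions of consecutive maps $g_t$ contract the level sets of $\phi_t$. Hence their first derivatives are at most $2^{CK}$, and their second derivatives are at most $\delta^{-2}/r_{j-1}$.

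Call a function \emph{slow} if its Lipschitz constant is at most $\delta^{-C}/r_{j-1}$. Let $r$ be an admissible value of $r_j$. Since $r\leq r_{j-1}\exp(-L^{0.7})$, slow functions vary by $O(\delta^{200})$ on balls of radius $r/\delta$. The same is true of $\sigma_t$, as one sees by applying the contraction of slopes over the previous $cL^{0.7}$ steps.

At a point $z=(x_0,y_0)$ of $U_t$, with $t\leq t_j$, let $\ell(z)=r/D\phi_t(z)(1,\sigma_t(z))$ be the local wavelength. We introduce affine coordinates $(p,q)$ at $z$. The function $p$ is the affine part of $\phi_t/r$ at $z$, and
\[
q=\big(y-y_0-(x-x_0)\sigma_t(z)\big)/\ell(z).
\]
In this subsection, the sign $\approx$ means equality up to $O(\delta^{100})$, within a bounded distance of $z$ in these coordinates. We record three facts.
\begin{enumerate}
\item[(a)] The coordinates at nearby points agree, up to a translation and such an error.
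\item[(b)] In the coordinates at $z$ and $g_tz$, we have $g_t(p,q)\approx(p,Aq)$ in $\mathcal C^1$, where $\|A\|\leq\lambda+C\va$ and $\|A^{-1}\|\leq C$. Longer compositions are approximated in the same way by the products of these linear maps.
\item[(c)] We have $\int u_t\,\partial_p\varphi\,dp\,dq\approx0$ for test functions $\varphi$ of bounded support and bounded $\mathcal C^1$ norm.
\end{enumerate}
Only (c) needs an argument. Let $Z$ be the vector field along $(1,\sigma_t)$ with $Z\phi_t=1$. It is carried along by the maps and $Zu_t=0$, so $\int u_t\dv(\varphi Z)=0$. Its divergence can be computed at the initial time, where it equals $\partial_x(1/\partial_x\phi_{t_e})=O(\delta^{-3}/r_{j-1})$. Since $rZ\approx\partial_p$, this gives (c).

\paragraph{Choice of the wavelength.}
The $K$ perturbations each have size $\va$, and $K\va$ is large. We choose the wavelengths so that, at most points, they are not active at the same time.

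Let $\kappa$ denote a smooth radial probability density supported in the unit ball, in any dimension, and let $\kappa_\varrho$ be its rescaling to radius $\varrho$. Define $\omega_{j,t}(z)\in[0,1]$ as the average of $|u_t*\kappa_{\delta r}-u_t*\kappa_{r/\delta}|$ over the ball of radius $C_*\ell(z)$ around $z$, where $C_*$ is a large constant. Up to a negligible error, $C\omega_{j,t}(z)$ bounds the integral of $u_t$ against any function of $(p,q)$ supported in that ball, with mean zero and bounded $\mathcal C^1$ norm.

Consider $cL^{0.6}$ admissible values of $r$, with consecutive ratios at least $\delta^{-2}$. For every slow weight $0\leq W\leq K$, Plancherel's theorem, applied on cubes where $W$ is almost constant, gives
\[
\sum_r\int\omega_{j,t}^2W\leq C\int W
\]
up to a negligible error. We use this with $W=1$ and with $W=\sum_{i<j}\omega_{i,t}^2$, and we sum over the at most $L^{1.01}$ times. By induction and the pigeonhole principle, there is a value $r=r_j$ such that, for both patterns,
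\[
\sum_t\int\omega_{j,t}^2\leq CL^{0.41},\qquad\sum_t\sum_{i<j}\int\omega_{i,t}^2\,\omega_{j,t}^2\leq CKL^{-0.19}.
\]
Here $\omega_{i,t}=0$ for $t\geq t_i$. Put $\bar\omega_t=\sum_{i<j}\omega_{i,t}$. Where $\bar\omega_t>2$, two of the terms are at least $1/K$. So the choices made at the previous steps give
\begin{equation}\label{crowded}
\sum_t\operatorname{vol}\{\bar\omega_t>2\}\leq L^{-0.18}.
\end{equation}
Let $(z_{t'})_{t'\geq t}$ be the orbit of $z\in U_t$. Fix a Lipschitz function $\zeta:\R\to[0,1]$ equal to one on $[0,2]$ and to zero on $[3,\infty)$, and set
\[
\zeta_t(z)=\min_{t'\geq t}\zeta\big(\bar\omega_{t'}(z_{t'})\big).
\]
This function is slow, and it is non-decreasing along orbits.

\paragraph{The vector field.}
Let $\alpha_t(z)\in[0,1]$ be the integral of $u_t$ against $\kappa(p-p(z))\kappa(q)$, in the coordinates at $z$. Put $\bar u(q)=\int u_t\,\kappa(p-p(z))\,dp$. Let $H=\frac12\log(A^*A)$, with $A$ as in (b), and let $\kappa^s(q)=\det(e^{sH})\,\kappa(e^{sH}q)$. By (a), (b) and (c),
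\[
\alpha_t\approx(\kappa*\bar u)(q),\qquad\alpha_{t+1}\circ g_t\approx(\kappa^1*\bar u)(q).
\]
Since $\partial_s\kappa^s=\dv(\kappa^sHq)$, we obtain
\[
\alpha_t-\alpha_{t+1}\circ g_t\approx\dv F,\qquad\text{where}\quad F=\Gamma*\bar u,\quad\Gamma(q)=-\int_0^1\kappa^s(q)Hq\,ds.
\]
The kernel $\Gamma$ is odd. So $F$ and its derivatives are $O(\omega_{j,t}(z))$ near $z$, up to a negligible error. Define
\begin{equation}\label{a}
a_t(z)=\sum_{t\leq t'<t_j}\zeta_{t'}(z_{t'})\big(\alpha_{t'}(z_{t'})-\alpha_{t'+1}(z_{t'+1})\big).
\end{equation}
Summation by parts gives $|a_t|\leq1$. By (b), we have $a_t\approx a(q)$ for a function $a$ of $q$ alone. Its derivatives of any fixed order are bounded, because those of the summands decay geometrically.

For $s\in[0,1]$ put $a^s=a-s\,\zeta_t(z)\dv F$, so that $a^1\approx a_{t+1}\circ g_t$. Define a function $\tilde p=\tilde p_s(p,q)$ and a divergence free vector field by
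\begin{equation}\label{field}
p=\tilde p+\va\,a^s(q)S(\tilde p),\qquad\Psi=\va\,\zeta_t(z)\,S(\tilde p)F(q),\qquad(\dot p,\dot q)=(-\dv_q\Psi,\ \partial_p\Psi).
\end{equation}
The flow of this field conserves $\tilde p_s$. Indeed, with $J=1+\va a^s\xi(\tilde p)$, we have
\[
\partial_p\tilde p=\frac1J,\qquad\partial_s\tilde p=\frac{\va\zeta_tS\dv F}J,\qquad\dot q=\frac{\va\zeta_t\xi F}J,\qquad\dot p=-\va\zeta_t\big(S\dv F+\xi\,F\cdot\nabla_q\tilde p\big),
\]
so that $\partial_s\tilde p+\dot p\,\partial_p\tilde p+\dot q\cdot\nabla_q\tilde p=0$.

The field \eqref{field} is the divergence of the bivector $\Psi\wedge\partial_p$. To get a global object, evaluate this bivector at each point $z$ in the coordinates at $z$, and convolve the result with $\kappa_{\delta r}$. By (a) and (c), before the convolution it agrees with the local model at any nearby point up to $O(\delta^{100})$. After the convolution it therefore agrees with it in $\mathcal C^6$, up to a negligible error. It vanishes away from the support of $u_t$. For $t<t_j$ we let $k_{j,t}$ be the time-one map of its divergence. This map moves a point $z$ by at most $C\ell(z)$.

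Within distance $\ell(z)$ of $z$, the derivative of the vector field is at most $C\va\,\zeta_t(z)\omega_{j,t}(z)$, up to a negligible error. Recall that $\zeta_t(z)=0$ as soon as $\sum_{i<j}\omega_{i,t}(z)\geq3$. So the sum of these bounds over all the waves is at most $C\va$, with a constant independent of $j$. The finer waves act first, and move $z$ by a negligible fraction of the coarser wavelengths. This proves the first bound in \eqref{induct} for the new maps $g_t\circ k_{j,t}$. The second one holds because $\|D^2k_{j,t}\|\leq C2^K/r_j$. Item 1 follows in the same way: the bivector field and its first derivative are $O(\ell^2)$ and $O(\ell)$, so the derivatives of a cut-off function contribute negligible terms.

\paragraph{The new phase.}
Define $\tilde\phi_t$ by evaluating $r\tilde p_0$ at each point in its own coordinates, and convolving in the same way. Then $\tilde\phi_{t_j}=\phi$. Since $\tilde p_s$ is conserved, the function
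\[
\tilde\phi_{t+1}\circ g_t\circ k_{j,t}-\tilde\phi_t
\]
is $r$ times a negligible quantity, and it has negligible gradient. Let $\phi'_t$ be the pull-back of $\phi$ by the new maps. Sum the previous differences along orbits, by backward induction on $t$, using the bound $2^{CK}$ for the derivatives of the later compositions. We find that $(\phi'_t-\tilde\phi_t)/r$ and $D(\phi'_t-\tilde\phi_t)$ are negligible. As $\partial_x\tilde\phi_t=(1+O(\va))\partial_x\phi_t$, this proves the last bound in \eqref{induct} and closes both inductions.

At the time $t_e$ nothing has yet acted on $\T\times U_{e,t_e}$, by (P2). There $\sigma_{t_e}=0$ and $u_{t_e}=\chi$. So \eqref{field} shows that $|\phi'_{t_e}-\phi_{t_e}|\leq r_j$ and, up to a negligible error,
\begin{equation}\label{jac}
\frac1{\partial_x\phi'_{t_e}}=\frac{1+\va\,a_{t_e}\,\xi(\phi'_{t_e}/r_j)}{\partial_x\phi_{t_e}}.
\end{equation}

\subsection{Conclusion of the Proof}

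After $j$ steps, label each initial point $(x,y)$ by $y$ and by the final value $\phi$ of its phase. Write $dx=\varrho_j(\phi,y)\,d\phi$. We want to show that $\varrho_j$ is close to $\theta_j/\theta$. We put $\Delta_j=\varrho_j-\theta_j/\theta$, and we let $\|\cdot\|$ be the norm of $L^2(\chi\,d\phi\,dy)$. We omit negligible errors.

By \eqref{jac}, we have $\varrho_j=\varrho_{j-1}(1+\va a\,\xi(\phi/r_j))$, where $a=a_{t_e}$. The functions $a$, $\varrho_{j-1}$ and $\theta_{j-1}$ are constant on $\phi$-intervals of length $r_j$. Let $\mathcal B$ be the set of points where $0<\chi<1$ or $\zeta_{t_e}<1$. By \eqref{crowded} and the invariance of volume, $\int_{\mathcal B}\varrho_{j-1}\chi\leq L^{-0.18}$. Off $\mathcal B$ the sum \eqref{a} telescopes, and $a=1-\bar\alpha$, where $\bar\alpha$ is the value of $\alpha_{t_j}$ along the orbit.

The previous waves stopped at least $L^{0.75}$ steps before $t_j$. In the norm of time $t_j$ they changed $y$ by at most $\exp(-cL^{0.75})$, which is a negligible fraction of $r_j$. It follows that
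\[
\bar\alpha=\mathcal K(\chi\varrho_{j-1}),
\]
where $\mathcal K$ is the convolution in $y$ with $\kappa_{r_j}$, for the norm of time $t_j$. In the standard norm this kernel varies at scales larger than $\exp(-CKL^{0.75})$, so it is constant on cells. By (P3) we get $\mathcal K\chi\leq\theta$ and
\[
\int\chi\,(\theta-\mathcal K\chi)=\int(\theta-\chi)\,\mathcal K\chi\leq\theta L^{-0.04}.
\]
The first inequality and Cauchy--Schwarz give $\|\mathcal K(\chi\Delta_{j-1})\|\leq\theta\|\Delta_{j-1}\|$. Hence
\[
\|\bar\alpha-\theta_{j-1}\|\leq\theta\|\Delta_{j-1}\|+L^{-0.02}.
\]
On $\mathcal B$ we use $|a|\leq1$ and $\theta_{j-1}^2\leq2\theta\varrho_{j-1}+\theta^2\Delta_{j-1}^2$. Altogether,
\[
\big\|\theta_{j-1}(a-1+\theta_{j-1})\big\|\leq C\theta\|\Delta_{j-1}\|+CL^{-0.02}.
\]
Now \eqref{mart} gives
\[
\Delta_j=\Delta_{j-1}+\va\,\xi(\phi/r_j)\Big(a\Delta_{j-1}+\frac{\theta_{j-1}}\theta(a-1+\theta_{j-1})\Big).
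\]
The two terms are orthogonal, because $\xi$ has mean zero. Therefore
\[
\|\Delta_j\|^2\leq(1+C\va^2)\|\Delta_{j-1}\|^2+C\va^2\eta^{-2}L^{-0.04},
\]
with an absolute constant $C$. We deduce that $\|\Delta_K\|^2\leq CL^{Cc_0}\eta^{-2}L^{-0.04}$, which is at most $\eta^8$ if $c_0$ is small. This fixes $c_0$.

By \eqref{converge}, the points of $\{\chi=1\}$ with $\Theta<1-\eta$ have measure at most $\int_{\{\Theta<1-\eta\}}\varrho_K\chi\leq3\eta^4$. Where $\varrho_K>(1+\eta)/\theta$ we have $\varrho_K\leq2\Delta_K/\eta$, so those points have measure at most $2\eta^3$. This proves item 3, and Lemma \ref{conc}.\qed

\section{Proof of the Inductive Step}\label{proofstep}

We return to the setting of Section \ref{prelim} and prove Theorem \ref{step}.

\subsection{The Perturbation}

On every box let $\phi=\langle v^+,x^+\rangle+\langle v^-,x^-\rangle$. Call a box $s$ \emph{regular} if $\theta_s\geq\eta$, and if its rows and its columns each fill a proportion at least $\theta_s-\frac12L^{-0.04}$ of it. By \eqref{selected} and the volume bound in (T1), the other boxes have $\pi$-measure at most $C\eta\log L$.

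The rows of a regular box, with the starting times and norms of Section \ref{nbhds}, form a pattern of density $\theta_s$. Here (P1) follows from \eqref{generic} and \eqref{norms}, (P2) from Lemma \ref{disjoint}, and (P3) from the selection of the edges. The columns form a second pattern, for $\hat f^{-1}$. Lemma \ref{conc} gives a function $\Theta_s$ and maps $g_t$ for both.

We lift the maps for the rows to the late sets $N_{e,t}$. In the patch, complete $x$ by orthogonal coordinates $x'$ in the direction $x^+$, multiply the bivector fields by $\psi^+$, and let the flows fix $x'$. We precompose $\hat f$ with these lifts. On the early sets we precompose $\hat f$ with the inverses of the corresponding lifts for the columns. By Lemma \ref{disjoint} these prescriptions are compatible, and they define $g\in\Diff^1(M)$. By item 1 of Lemma \ref{conc}, $d_{\mathcal C^1}(f,g)\leq C/\log L$.

In box coordinates, a lifted map moves $x^+$ by at most $\delta^{-1}$ times the change in $x$, by \eqref{generic}. So an orbit that leaves $D_e$ with $x^+\in(1-3\delta)I^+$ and $\chi_e(y)=1$ stays in $\{\psi^+=1\}$ and in the sets $N_{e,t}$. Its coordinates $(x,y)$ follow the maps of Lemma \ref{conc} exactly. We say that such a point of $D_e$ is \emph{forward good} if the last box of $e$ is regular and $(x,y)$ satisfies item 3. \emph{Backward good} points are defined symmetrically.

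Let $s$ be regular. Let $O_s\subset s$ be the set of arrival points of the forward good points, and $O'_s\subset s$ the set of departure points of the backward good ones. Each fills a proportion at least $\theta_s-C\eta^2$ of $s$. Both lie in $\{\Theta_s\circ\phi\geq1-\eta\}$, which fills a proportion at most $(1+2\eta)\theta_s$. Hence
\begin{equation}\label{match}
m(O_s\,\triangle\,O'_s)\leq C\eta\,\theta_s\,m(s).
\end{equation}
A \emph{transition} is a piece of $g$-orbit from a set $D_e$ to a set $D_{e'}$ through a point of $O_s\cap O'_s$. By \eqref{match}, the points of $\bigcup_eD_e$ at which no transition starts, or no transition ends, have measure at most $C\eta|P|\log L$.

\subsection{The Law of the Itineraries}

We compare the itineraries of $g$ with the following stationary process. Let $(s_k)$ be the Markov chain whose consecutive pairs have law $P/|P|$. Given this chain, choose independent points $z_k\in s_k$, with density proportional to $\Theta_{s_k}\circ\phi$, or uniformly if $s_k$ is not regular. Mark each integer independently with probability $1/R$.

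The $x^+$-cell of $z_k$ and the $x^-$-cell of $z_{k+1}$ determine a class. Choose $e_k$ among the edges of this class that carry the same mark as $k$. The probability of $e$ is $w_e$ divided by the bound that was imposed on the total volume of those edges. With the remaining probability, $e_k$ is a dummy symbol.

\begin{lemma}\label{law}
Let $n\leq L^{2b}$. For a sequence of edges $e_0,\dots,e_n$, let $Z$ be the set of points of $D_{e_0}$ that make $n$ transitions through $D_{e_1},\dots,D_{e_n}$. The numbers $m(Z)/|P|$ differ from the law of the process by at most $Cn\eta\log L$ in total variation.
\end{lemma}

\begin{proof}
By \eqref{selected}, \eqref{match} and the invariance of volume, the sum of these numbers is at least $1-Cn\eta\log L$. So it is enough to bound each of them by $(1+C\eta)^n$ times the corresponding probability.

As in \eqref{cross}, a point of $Z$ is determined by its initial $x^-$ and its final $x^+$. We need a lower bound for the determinant of the derivative of the final $x^+$ with respect to the initial one. We follow the image of the space $\{x^-=0\}$, and we cut the orbit at the boxes and at the sets $D_e$. At each cut this image is a graph of negligible slope in patch coordinates. Indeed, it lies in the unstable cone, and $g$ has been affine for the last $cL^{0.1}$ steps.

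Let $T$ be the derivative between two consecutive cuts, with blocks $T_{\pm\pm}$. The matrix $T_{++}^{-1}T_{+-}$ is bounded, since the stable cone is backward invariant. So the determinant along our graph is $\det T_{++}$, up to a negligible relative error.

From $D_e$ to the box $s$, in box coordinates, $x^+$ is changed by a vector that depends only on $(x,y)$. Hence $\det T_{++}$ is the affine determinant multiplied by $\partial_x(x\circ\mathcal G)$. This factor is at least $(1-2\eta)\theta_s$, by item 3 of Lemma \ref{conc}, since the final slope is negligible. From $s$ to $D_{e'}$ we get the same factor, by time reversal and the identity $\det T_{++}=\det T\cdot\det(T^{-1})_{--}$. The change of variables formula now gives
\[
m(Z)\leq(1+C\eta)^n\,w_{e_0}\prod_{k=1}^n\frac{w_{e_k}}{\theta_{s_k}^2m(s_k)},
\]
where $s_k$ is the box between $e_{k-1}$ and $e_k$.

The function $\Theta_s\circ\phi$ is constant on products of cells, up to a negligible error. So, up to a negligible relative error, the probability of our sequence is
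\[
\frac{w_{e_0}}{|P|}\prod_{k=1}^n\frac{w_{e_k}}{\theta_{s_k}m(s_k)}\cdot\frac{\Theta_{s_k}(\phi_k)}{\theta_{s_k}},
\]
where $\phi_k$ is a value of $\phi$ on $X_{e_k}\times Y_{e_{k-1}}$. If $Z$ is not empty, this product is within $2\exp(-L^{0.74})$ of a point of $O_{s_k}$, by item 2 of Lemma \ref{conc}. Thus $\Theta_{s_k}(\phi_k)\geq1-2\eta$, and the bound follows.
\end{proof}

\subsection{The New Tower}

Recall that $R=L^{b+b^2/2}$, and put $R_0=\lceil L^b\log^2L\rceil$ and $R_1=\lceil R\log L\rceil$. Let $B'$ be the set of points that lie in $D_e$ for a marked edge $e$, make $2R_1$ transitions in both directions of time, and reach the next marked edge after a number of transitions between $3R_0$ and $R_1$. Let $\tau'$ be the number of iterates that this takes.

Since $\eta=L^{-10b}$, the error in Lemma \ref{law} is less than $L^{-5b}$, even after conditioning on a mark. The marks of the process are independent, so
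\[
(1-CR_0/R)\,|P|/R\leq m(B')\leq|P|/R,\qquad 2R_0C_1L\leq\tau'\leq(R_1+1)\max\tau.
\]
This gives $m(B')\geq(L')^{-2}$, the bounds $C_1L'\leq\tau'\leq(L')^{1+b}$, and the bound on the spread. We check the remaining conditions.

(T1). All widths $\ell^\pm$ are at least $\exp(-CL^{1+b})$. So the $e^{-L'}$-neighbourhood of the new endpoints lies in the marked sets $D_e$, whose volume is at most $2m(B')$. It even lies in the sets $N_{e,t}$ of their middle times. By Lemma \ref{disjoint}, the new segments do not meet these sets at intermediate times.

(T2). Near a transition, $g$ is an affine map composed with one of the lifts. Its $\mathcal C^4$ norm there is at most $\exp(CL^{1+b})\leq e^{L'}$. Each new segment is preceded and followed by at least $R_1$ transitions.

(T3). A new segment stays $e^{-L}$-close to a concatenation of old ones. Any part of it follows complete old segments and at most two incomplete ones. So the sum of $h^\pm$ over $n$ consecutive points is at most $2L-(\beta-Ce^{-L})n$. This implies (T3) with $L'$ and $\beta'$, since $2L\leq\frac12L^{-b}\tau'$.

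(T4). Consider the two windows of $2R_0+1$ edges centered at two consecutive marks of the process. With probability $1-O(R_0/R)$ they contain no other mark and are at distance at least $R_0$. By item 2 of Lemma \ref{balance}, each step of the chain $(s_k)$ contracts total variation by a factor $1/2$ at least. So, given such marks, the two windows are independent and identically distributed up to an error $C2^{-R_0}$, and their common law does not depend on the other marks. By Lemma \ref{law}, the same holds for the itineraries of the points of $B'$, with total error $O(R_0/R)\leq\gamma'$.

Finally, two orbits with the same window pass through the same patches. Their difference at its center lies in one of the two cones. By \eqref{cones} and the estimate in (T3), it is at most $\exp(-cR_0L)\leq e^{-C_2L'}$. Choosing one point for each window, we obtain the required coupling.

It remains to estimate the mass. By Lemma \ref{law}, outside a subset of $\bigcup_eD_e$ of measure $C\gamma'|P|$, each point lies on a new segment together with its whole passage along its edge. The new mass is thus at least $\sum_ew_e\tau_e-C\gamma'|P|\max\tau$. With \eqref{selected}, this ends the proof of Theorem \ref{step}.\qed

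\section{The Iterative Scheme}\label{scheme}

\subsection{The First Tower}

Let $f$ be a smooth volume preserving map close to $f_0$. As $f_0$ is ergodic, some finite Birkhoff average of $h^\pm$ under $f$ is close in $L^1$ to $\int h^\pm dm$. So both limiting averages are less than $-2\beta_0$ on a set of positive volume, where the exponents of $f$ are non-zero by \eqref{cones}. By Pesin's theory \cite{Pe}, this set contains an ergodic component of positive volume. The component has positive entropy, and it splits into $N$ cyclically permuted parts on which $f^N$ is mixing. Let $\mu$ be the normalized volume on one of them.

Let $\mathcal P$ be the partition of the simplices by a grid of side comparable to $e^{-C_2L}$, whose elements have diameter at most $e^{-C_2L}$.

\begin{lemma}\label{finemixing}
As $L\to\infty$, uniformly over the multiples $n\geq C_1L$ of $N$,
\[
\sum_{A,A'\in\mathcal P}\big|\mu(A\cap f^{-n}A')-\mu(A)\mu(A')\big|\to0.
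\]
\end{lemma}

\begin{proof}
Cover all but a small part of $\mu$ by finitely many disjoint small subsets of a Pesin block. Each is partitioned by local stable manifolds and by local unstable manifolds. These contract at rate $Ce^{-\beta_0t}$, forwards and backwards respectively, with a constant depending on the block. By the absolute continuity theorem \cite{Pe}, the joint law of the two leaves through a point is absolutely continuous with respect to the product of their laws. Approximate the density in $L^1$ by a function which is constant on the rectangles of a finite product partition. We obtain a finite valued function $I$, independent of $L$, given which the two leaves are independent. Here and below, statements hold up to an arbitrarily small error in total variation.

Write $n=n_1+n_2+n_3$, with each term a multiple of $N$ larger than $n/4$. For a random point $z$, let $A$ and $A'$ be the elements of $\mathcal P$ containing $f^{-n_1}z$ and $f^{n_2+n_3}z$. Put $I=I(z)$ and $I'=I(f^{n_2}z)$.

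Since $C_1\gg C_2/\beta_0$, the element $A$ is a function of the unstable leaf of $z$, and $A'$ is a function of its stable leaf. By Lusin's theorem, $I'$ is also a function of the stable leaf when $L$ is large. So $A$ is independent of $(I',A')$ given $I$. In the same way, $A'$ is independent of $(A,I)$ given $I'$. Finally $I$ and $I'$ are independent, by mixing. Hence $A$ and $A'$ are independent.
\end{proof}

\begin{lemma}\label{first}
Let $\gamma>0$ and $z_*\in M$. For every large $L$ there is an $(L,\gamma,2\beta_0)$-tower $(f,B,\tau)$ with $\max\tau\leq2\min\tau$, whose segments avoid the ball of radius $3e^{-L}$ around $z_*$. Its mass is bounded below independently of $L$.
\end{lemma}

\begin{proof}
Let $H=\lceil C_1L\rceil$. Group the elements of $\mathcal P$ into \emph{large cubes} of side about $e^{-L/2}$. Let $n\in[H,2H]$ be a multiple of $N$. We call an orbit segment of length $n$ \emph{admissible} if:
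\begin{itemize}
\item it satisfies (T3) with $\beta=2\beta_0$;
\item it stays at distance $3e^{-L}$ from $z_*$ and from the boundaries of the large cubes;
\item the large cubes of its two ends contain no other point of the segment.
\end{itemize}
Segments are admissible with $\mu$-probability $1-o(1)$, uniformly in $n$. For the first condition this is Birkhoff's theorem, and for the second it is a volume estimate. For the third, fix a partition with piecewise smooth boundary and positive entropy. For most points, a return within distance $Ce^{-L/2}$ repeats the name of length $cL$, where here $c$ may depend on $f$. By the theorem of Ornstein and Weiss \cite{OW}, this takes a time exponential in $L$. The same holds backwards.

Fix a small $\vartheta>0$ and put $q=\vartheta/H$. Let $\Sigma_0$ be the union of a random family of large cubes, each chosen independently with probability $q$. With high probability, $\mu(\Sigma_0)$ and $m(\Sigma_0)$ are $(1+o(1))q$.

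Consider the admissible segments of length $n$ with both ends in $\Sigma_0$. By Lemma \ref{finemixing}, their distribution on $\mathcal P\times\mathcal P$ differs from the restriction of $\mu\otimes\mu$ to $\Sigma_0\times\Sigma_0$ by $o(q^2)$, in expected total variation. Those that also visit $\Sigma_0$ at an intermediate time have expected measure at most $2Hq^3=2\vartheta q^2$. We sum over $n$ and use Markov's inequality, to fix $\Sigma_0$ so that the total error is at most $C\vartheta q^2H/N$.

Let $B$ be the set of first points of the remaining segments, and let $\tau$ be the first return time to $\Sigma_0$. Then (T4) holds if $\vartheta$ is small, and $\mu(B)\geq\vartheta q/2N$. This gives the lower bounds on $m(B)$ and on the mass, and the volume bound in (T1). The other conditions hold by construction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix a small $\gamma$. Take the tower of Lemma \ref{first} with $L=L_0$ large, and apply Theorem \ref{step} repeatedly. We get $(L_k,\gamma_k,\beta_k)$-towers $(f^{(k)},B_k,\tau_k)$. Since $\log L_k\geq(1+b)^k\log L_0$, the sums of $1/\log L_k$ and of any negative power of $L_k$ tend to zero as $L_0\to\infty$. So the assumptions of Theorem \ref{step} hold at every step. The maps $f^{(k)}$ converge in $\Diff^1(M)$ to a map $g$, which is as close to $f_0$ as we wish.

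The first spread is at most twice the first mass. So the first step loses at most half of the mass, if $\gamma$ is small. By induction the $k$-th spread is at most $L_k^{b^3}$, while $\gamma_k\leq L_k^{-b^2/4}$ for $k\geq1$. The later steps therefore lose at most $C\sum_kL_k^{b^3-b^2/8}$ in total. If $L_0$ is large, all the masses are thus bounded below by a positive constant.

Let $m_k$ be the restriction of $m$ to the set $\{(f^{(k)})^tz: z\in B_k,\ 0\leq t<\tau_k(z)\}$. It differs from its image under $f^{(k)}$ by at most $2m(B_k)\leq2/L_k$ in total variation. So any weak limit $m_\infty$ of these measures is $g$-invariant. It is non-zero, and $m_\infty\leq m$. Its support $\Lambda$ is then a compact invariant set of positive volume.

All the segments lie within $\sum_ke^{-L_k}<2e^{-L_0}$ of those of the first tower. Hence $\Lambda$ misses a ball around $z_*$, and $m(\Lambda)<1$. In view of Section \ref{dominated}, this proves Theorem \ref{main}.\qed

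\end{document}
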